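# Bulk universality for Brownian motion on GL(N,ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalues of Brownian motion on $\mathrm{GL}(N,\mathbb C)$ have Ginibre local statistics at every bulk point and every positive time. We also prove a local law on all mesoscopic scales. The results hold for the whole nondegenerate elliptic family of Brownian motions. Universality follows from a general criterion, which assumes only a local law for one regularized log-determinant and a one-sided second-order bound on the logarithm of the matrix density.

## 1. Introduction

### 1.1 The model and previous results

Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $W_1,W_2$ be independent Hermitian Brownian motions with $\mathbb E\operatorname{tr}W_i(s)^2=s$. Put
$$W=e^{i\vartheta}(\alpha_1W_1+i\alpha_2W_2),\qquad \alpha_1,\alpha_2>0,\quad \alpha_1^2+\alpha_2^2=1.$$
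The law of $W$ is determined by $\zeta=e^{2i\vartheta}(\alpha_1^2-\alpha_2^2)$, which can be any point of the open unit disc. Brownian motion on $\mathrm{GL}(N,\mathbb C)$ is the solution of
$$dB_s=B_s\,dW_s+\tfrac{\zeta}{2}B_s\,ds,\qquad B_0=I.$$
The standard case is $\zeta=0$. Kemp's heat kernel measure $\mu^N_{s,t}$ [21] is the law of $B_s$ with $\zeta=t/s-1$.

The large-$N$ problem goes back to Biane [5].

* Cébron [8] and Kemp [20, 21] proved convergence in $*$-distribution to a free multiplicative Brownian motion $b_t$. In [21], the eigenvalues are controlled only through holomorphic test functions.
* Banna, Capitaine and Cébron [4] proved almost sure convergence in $*$-distribution, and strong convergence, for all $\zeta$.
* Driver, Hall and Kemp [11], Ho and Zhong [16], and Hall and Ho [14] computed the Brown measure of $b_t$.
* Brailovskaya, Cook, Kemp and Parraud [7] proved that the empirical eigenvalue distribution converges to this Brown measure.

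To my knowledge, the last result is the strongest one known for the bulk eigenvalues. It concerns the macroscopic scale.

Ginibre bulk statistics are known for matrices with i.i.d. entries, by Tao and Vu [28] under moment matching and by Maltsev and Osman [24] in general. They are also known for additive deformations of the Ginibre ensemble [2, 24, 30]. The proofs depend on independent entries or on integral formulas for an additive Gaussian component. The law of $B_t$ provides neither.

### 1.2 Results

We first describe the Brown measure. For $\theta\in\mathbb R/2\pi\mathbb Z$ and $\chi>0$, let
$$T(\chi,\theta)=\frac{2\chi(\cosh\chi-\cos\theta)}{\sinh\chi}
=\chi\Big[(1+\cos\theta)\tanh\frac\chi2+(1-\cos\theta)\coth\frac\chi2\Big].$$
We have $\partial_\chi T>0$. If $2(1-\cos\theta)<t$, let $\chi(\theta)$ be the unique solution of $T(\chi,\theta)=t$, and put $\psi(\theta)=\chi(\theta)\sin\theta/\sinh\chi(\theta)$. The *bulk* $\Sigma$ is the set of points
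$$z=\exp\big(x+i\theta+\zeta(x-i\psi(\theta))\big),\qquad 2(1-\cos\theta)<t,\quad |x|<\chi(\theta).\tag{1.1}$$
This is the open set $\Sigma_{t,\,t(1+\zeta)}$ of [14], and it carries all the mass of the Brown measure. The density of that measure is
$$\rho(z)=\frac{1+\psi'}{2\pi t|z|^2\mathcal J},\qquad
\mathcal J=\frac{(1+\psi')(1-|\zeta|^2)+(1-\psi')|1+\zeta|^2}{2}.\tag{1.2}$$
We rederive (1.2) in Section 5, where we also show that $|\psi'|<1$. Finally, put
$$h_0(z)=\frac{\sqrt{\chi(\theta)^2-x^2}}{t|z|}.\tag{1.3}$$

The *Ginibre point process* is the determinantal process on $\mathbb C$ with kernel
$$\mathsf K(w,w')=\pi^{-1}e^{w\bar w'-|w|^2/2-|w'|^2/2}.$$
Throughout, $G$ is an $N\times N$ matrix of independent centered complex Gaussians of variance $1/N$. Singular values are listed in increasing order.

**Theorem A.** *Fix $t>0$ and $|\zeta|<1$. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $B_t$.*

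**(a) Local law.** *Let $\mathcal K\subset\Sigma$ be compact and let $\varepsilon,D>0$. For all large $N$ and every $\varphi\in C^2$ supported in $\mathcal K$,*
$$\mathbb P\Big(\Big|\sum_j\varphi(\lambda_j)-N\int\varphi\rho\,d^2z\Big|>N^\varepsilon\|\Delta\varphi\|_{L^1}\Big)\le N^{-D}.$$

**(b) Bulk universality.** *For every $z_0\in\Sigma$, the points $w_j=\sqrt{\pi\rho(z_0)N}\,(\lambda_j-z_0)$ converge in distribution to the Ginibre point process. Moreover, for all $k\ge1$ and $\varphi\in C_c(\mathbb C^k)$,*
$$\mathbb E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}\varphi(w_{j_1},\dots,w_{j_k})\longrightarrow\int_{\mathbb C^k}\varphi(w)\det[\mathsf K(w_a,w_b)]_{a,b\le k}\,d^{2k}w.$$

**(c) Small singular values.** *For every $z_0\in\Sigma$ and fixed $\ell$, the vector $(Nh_0(z_0)\sigma_j(B_t-z_0))_{j\le\ell}$ has the same limit law as $(N\sigma_j(G))_{j\le \ell}$.*

The norm $\|\Delta\varphi\|_{L^1}$ is invariant under dilations, so (a) covers all scales down to $N^{-1/2+\varepsilon}$. We do not treat the edge of $\Sigma$, the degenerate case $|\zeta|=1$, or the general initial conditions allowed in [7].

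**Conventions.** We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. It holds *with high probability* (w.h.p.) if it fails with probability $O(N^{-c})$ for some $c>0$. We write $Y\prec Z$, or $Y=O_\prec(Z)$, if $|Y|\le N^\varepsilon Z$ w.o.p. for every $\varepsilon>0$.

For a random $N\times N$ matrix $B$, set
$$f(z,\eta)=\operatorname{tr}\log\big((B-z)(B-z)^*+\eta^2\big).$$
The general criterion has two hypotheses.

**(D)** $B$ has a Schwartz density $p$ on $M_N(\mathbb C)$. There is a Borel function $K$ with values in $[1,\infty]$ such that $\mathbb EK(B)^k\le C_{k,\varepsilon}N^\varepsilon$ for all $k,\varepsilon>0$, and
$$\log p(b+H)\ge\log p(b)+d\log p(b)[H]-NK(b)\|H\|_2^2\tag{1.4}$$
whenever $p(b)>0$, $K(b)<\infty$ and $\|H\|_2\le1/K(b)$.

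**(L)** There are $c>0$ and a function $S$, independent of $N$ and smooth on $\{|z-z_0|\le c,\ 0\le\eta\le c\}$, such that
$$h_0:=\tfrac12\partial_\eta S(z_0,0)>0,\qquad \rho:=\tfrac1{4\pi}\Delta_zS(z_0,0)>0.$$
For every $\delta>0$, uniformly in $|z-z_0|\le c$ and $N^{-1+\delta}\le\eta\le c$,
$$|f-S|\prec\frac1N,\qquad |\mathbb Ef-S|\prec\frac1{N^2\eta}.$$

**Theorem B.** *If $B$ satisfies (D) and (L), then conclusions (b) and (c) hold for $B$ at $z_0$, with the constants $\rho$ and $h_0$ from (L).*

### 1.3 Method

Condition on everything except the block of $B-z_0$ that carries its $n\approx N^{1/10}$ smallest singular values. A double integration by parts shows that $p$ is nearly constant along this block. Up to a small error in total variation, the block is therefore invariant under left and right unitary multiplication.

A volume argument shows that the corresponding left and right singular subspaces are nearly orthogonal. This reduces the local eigenvalue problem to a nearly linear $n\times n$ pencil. The determinant of that pencil has the same limit as the determinant defining the spherical ensemble, whose zeros are explicitly known.

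Several ingredients have precedents.

* Conditioning a log-gas on its exterior particles comes from Bourgade, Erdős and Yau [6].
* Singular vector overlap bounds for i.i.d. matrices were proved, by multi-resolvent methods, in [9].
* Limits of characteristic polynomials were studied by Krishnapur and Virág [23]. Hard-edge determinants for matrix ratios were studied by Vianna [29].
* Section 5 combines the Hamilton–Jacobi approach of [11, 14] with the method of characteristics for local laws [1, 17].
* Section 6 is a probabilistic version of a matrix Harnack inequality in the spirit of Hamilton [15].

Sections 2–4 prove Theorem B. Sections 5 and 6 verify (L) and (D) for $B_t$.

## 2. Consequences of the local law

In Sections 2–4 we assume (D) and (L).

The function $Nf$ is the logarithm of the absolute value of the determinant of
$$\begin{pmatrix}-i\eta&B-z\\(B-z)^*&-i\eta\end{pmatrix}.$$
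This matrix is real-affine in $(z,\eta)$, and its inverse has norm at most $1/\eta$. Hence, deterministically,
$$|\nabla^kf|\le C_k\eta^{-k}\qquad(k\ge1).\tag{2.1}$$
A union bound over a grid shows that the first estimate in (L) holds simultaneously in $(z,\eta)$.

We use the Landau–Kolmogorov inequality in the following form. Suppose that $|\nabla^kg|\le C_k\ell^{-k}$ for all $k\ge1$ on a cube of side $\ell$, and that $|g|\le a$ there, with $N^{-2}\le a\le1$. Then, on that cube,
$$|\nabla^jg|\le C_{j,\varepsilon}N^\varepsilon a\,\ell^{-j}.\tag{2.2}$$
Indeed, rescale to the unit cube and apply $\|g\|_{C^j}\le C\|g\|_\infty^{1-j/k}\|g\|_{C^k}^{j/k}$ with $k$ large.

Write the singular value decomposition as $X=B-z_0=\sum_j\sigma_ju_jv_j^*$, and put
$$h(\eta)=\tfrac12\partial_\eta f(z_0,\eta)=\frac1N\sum_j\frac{\eta}{\sigma_j^2+\eta^2}.$$
By (L) and (2.2), for $N^{-1+\delta}\le\eta\le1$,
$$h=h_0+O(\eta)+O_\prec\Big(\frac1{N\eta}\Big),\qquad |h'|\prec1+\frac1{N\eta^2},\qquad|\mathbb Eh'|\prec1+\frac1{N^2\eta^3}.\tag{2.3}$$
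In particular, w.o.p. $h(\eta)\le C$ for all $\eta\ge N^{-1+\delta}$.

Set $\kappa=2h_0/\pi$ and $s_j=\kappa N\sigma_j$. Then
$$\sum_j\frac{\mu}{s_j^2+\mu^2}=\frac1\kappa\,h\Big(\frac{\mu}{\kappa N}\Big).\tag{2.4}$$

**Lemma 2.1.** *Fix $\delta,\varepsilon>0$. W.o.p., $\#\{j:s_j\le\ell\}\le C\ell$ for all $\ell\ge N^\delta$, and*
$$|s_j/j-1|\le\varepsilon,\qquad\sum_{i>j}s_i^{-2}\le C/j\qquad(N^\delta\le j\le N^{1-\delta}).$$

*Proof.* The counting bound follows from (2.4) and $h\le C$.

W.o.p., $|h-h_0|\le N^{-\delta/4}$ on $[N^{-1+\delta/2},N^{-\delta/2}]$. Take any sequence of configurations with this property and any sequence $j=j_N$ in the stated range. By (2.4), the measures $m_N=j^{-1}\sum_i\delta_{s_i/j}$ satisfy
$$\int\frac{y}{x^2+y^2}\,m_N(dx)\to\frac\pi2\qquad\text{for every }y>0.$$
By the continuity theorem for Stieltjes transforms, in the variable $x^2$, $m_N$ converges vaguely to Lebesgue measure on $[0,\infty)$. Thus $s_j/j\to1$. The last bound follows from (2.4) with $\mu=j$. ∎

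This proof uses only the first estimate in (2.3). That estimate holds for $X=G$ with $h_0=1$, by the local law for the Hermitization of $G$ [3]. So Lemma 2.1 also holds for $s_j^G=(2/\pi)N\sigma_j(G)$.

**Lemma 2.2.** *For each $\delta>0$ there is an event $\Omega$ of overwhelming probability such that, for all $k$,*
$$\sup_{|z-z_0|\le c}\big\|\mathbf 1_\Omega\,N\big(f(z,0)-S(z,0)\big)\big\|_{L^k(\mathbb P)}\le C_kN^{2\delta}.\tag{2.5}$$
*Consequently, for fixed $L$, the number $\mathcal N_L$ of eigenvalues within distance $L/\sqrt N$ of $z_0$ satisfies $\mathcal N_L\prec1$.*

*Proof.* Condition on all entries except $B_{ab}$. Average the exponential of (1.4) over $\pm H$, which removes the linear term, and integrate over a disc of radius $1/N$. This shows that the conditional density of $B_{ab}$ is at most $N^2$ at points where $K\le N$.

By Cramer's rule, $((B-z)^{-1})_{ba}=1/(B_{ab}-c_{ab})$ almost surely, where $c_{ab}$ does not depend on $B_{ab}$. If $\sigma_1(B-z)\le x$, some entry of the inverse has modulus at least $1/(Nx)$. Therefore
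$$\mathbb P\big(K\le N,\ \sigma_1(B-z)\le x\big)\le\pi N^6x^2.$$

We may assume that $\delta$ is small. For $\eta=N^{-1+\delta}$, termwise comparison gives
$$0\le f(z,\eta)-f(z,0)\le\eta\,\partial_\eta f(z,\eta)\,\big[1+\log(1+\sigma_1(B-z)^{-2})\big].$$
Let $\Omega$ be the event that $K\le N$ and that $|f-S|\le N^{-1+\delta}$ and $\partial_\eta f\le C$ at this $\eta$, for all $z$ in the disc. Since $|S(z,\eta)-S(z,0)|\le C\eta$, we get (2.5).

We have $\sum_j\varphi(\lambda_j)=\frac N{4\pi}\int\Delta\varphi(z)\,f(z,0)\,d^2z$. Minkowski's and Markov's inequalities then give
$$\Big|\sum_j\varphi(\lambda_j)-\frac N{4\pi}\int\varphi\,\Delta S(\cdot,0)\,d^2z\Big|\prec\|\Delta\varphi\|_{L^1}\tag{2.6}$$
for $\varphi$ supported where (2.5) holds. A bump function on scale $N^{-1/2}$ gives $\mathcal N_L\prec1$. ∎

## 3. Two estimates on the small singular subspaces

Let $P_\eta$ and $Q_\eta$ be the projections onto the spans of $\{u_j:\sigma_j\le\eta\}$ and $\{v_j:\sigma_j\le\eta\}$, respectively.

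### 3.1 Overlaps

**Lemma 3.1.** *Uniformly in $\eta\ge N^{-1+\delta}$, we have $\|P_\eta Q_\eta\|^2\prec\eta$.*

*Proof.* Fix $\gamma>0$. We must show that $\|P_\eta Q_\eta\|^2\le N^\gamma\eta$ w.o.p., so we may assume $\eta\le N^{-\gamma}$. Put
$$m=N\eta,\qquad k=\lfloor\kappa m/2\rfloor,\qquad K_0=N^{\gamma/4}.$$
The event $\Omega=\{K\le K_0,\ h(\eta)\le C,\ \sigma_{k+1}\le\eta\}$ holds w.o.p.

Given $B$, sample a centered complex Gaussian vector $v$ with covariance $(X^*X+\eta^2)^{-1}$. The joint density of $(B,v)$ is
$$\pi^{-N}p(B)\det(X^*X+\eta^2)\,e^{-|Xv|^2-\eta^2|v|^2}.\tag{3.1}$$
Put $\hat v=v/|v|$ and
$$a=\eta^2\,\hat v^*(XX^*+\eta^2)^{-1}\hat v\ \ge\ \tfrac12|P_\eta \hat v|^2.$$

*Step 1: if the overlap is large, then $a$ is large with probability at least $e^{-m}/4$.* Suppose that $B\in\Omega$ and that some unit vector $v_0\in\operatorname{ran}Q_\eta$ satisfies $|P_\eta v_0|^2>N^\gamma\eta$. The covariance of $v$ dominates $v_0v_0^*/(2\eta^2)$. We may therefore write
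$$v=\frac{g}{\sqrt2\,\eta}v_0+v',$$
where $g$ is a standard complex Gaussian, $v'$ is independent of $g$, and $\mathbb E|v'|^2\le Nh/\eta\le Cm/\eta^2$.

With probability at least $e^{-m}/4$, the three conditions
$$|g|^2\ge m,\qquad|v'|^2\le2Cm/\eta^2,\qquad\operatorname{Re}\langle gP_\eta v_0,P_\eta v'\rangle\ge0$$
all hold. They imply $a\ge a_0:=c_0N^\gamma\eta$, for a constant $c_0>0$. Thus
$$\mathbb P\big(\Omega,\ \|P_\eta Q_\eta\|^2>N^\gamma\eta\big)\le4e^m\,\mathbb P(\Omega,\ a\ge a_0).\tag{3.2}$$

*Step 2: a small-ball estimate.* Write $X=Y+\hat vr^*$, where $Y=(I-\hat v\hat v^*)X$ and $r=X^*\hat v$. Then $X^*X=Y^*Y+rr^*$. The rank-one perturbation formulas give
$$a^{-1}=1+r^*(Y^*Y+\eta^2)^{-1}r,\qquad\det(X^*X+\eta^2)=a^{-1}\det(Y^*Y+\eta^2).$$

Choose, measurably in $(v,Y)$, a $k$-dimensional subspace $\mathcal E\perp v$ inside the span of the $k+1$ lowest eigenvectors of $Y^*Y$. Condition on $v$, on $Y$, and on the component of $r$ orthogonal to $\mathcal E$. Let $x\in\mathcal E$ be the remaining component. The vector $Xv$ does not depend on $x$. By (3.1), the conditional density of $x$ is therefore proportional to $p/a$.

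Consider a fiber that meets $\Omega$. Since $Y^*Y\le X^*X$, the $k+1$ lowest eigenvalues of $Y^*Y$ are at most $\eta^2$. Hence $a^{-1}\ge|x|^2/(2\eta^2)$ on the whole fiber, and
$$\{a\ge a_0\}\subset\{|x|\le r_1\},\qquad r_1^2=2\eta^2/a_0.$$
Put $r_0^2=k/(NK_0)$. For large $N$ we have $r_0\le1/K_0$ and $r_1^2/r_0^2\le CN^{-3\gamma/4}$.

Let $x$ be a point of the fiber in $\Omega\cap\{a\ge a_0\}$. If $2r_1<|w|\le r_0$, then $a(x+w)<a_0$. By (1.4), averaged over $\pm w$,
$$\int_{\mathcal E}\frac pa\ \ge\ \frac1{a_0}\int_{2r_1<|w|\le r_0}p(x+w)\,dw\ \ge\ \frac{p(x)}{a(x)}\cdot\frac{e^{-k}}2\operatorname{vol}\{|w|\le r_0\}.$$
This bounds the conditional density at $x$. Integrating over $|x|\le r_1$ yields
$$\mathbb P(\Omega,\ a\ge a_0)\le2(e\,r_1^2/r_0^2)^k\le e^{-c\gamma m\log N}.$$
Insert this in (3.2) and use $m\ge N^\delta$. ∎

Define
$$\mathsf T_{ij}=\kappa\sqrt N\,u_i^*v_j,\qquad \mathsf D=\operatorname{diag}(s_j).$$
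In the singular bases, $\kappa N(X-w/\sqrt N)$ is the matrix $\mathsf D-w\mathsf T$.

**Corollary 3.2.** *For $N^\delta\le\mu\le N$, the matrix $\mathsf T_\mu=(\mathsf D+\mu)^{-1/2}\mathsf T(\mathsf D+\mu)^{-1/2}$ satisfies*
$$\|\mathsf T_\mu\|\prec\mu^{-1/2},\qquad\|\mathsf T_\mu\|_2\prec1.$$

*Proof.* Group the indices dyadically according to $s_j+\mu\asymp\ell$. Put all indices with $s_j\ge N$ in one group, with $\ell=N$. There are $O(\log N)$ groups.

By Lemmas 2.1 and 3.1, a block of $\mathsf T$ between groups $\ell\le\ell'$ has rank $O(\ell)$ and norm $O_\prec(\sqrt{\ell'})$. The corresponding block of $\mathsf T_\mu$ has norm $O_\prec(\ell^{-1/2})$, and hence Hilbert–Schmidt norm $O_\prec(1)$. Sum over the blocks. ∎

### 3.2 The gradient of the log-density

Let $\Xi=\nabla\log p(B)$, the gradient for the inner product $\operatorname{Re}\operatorname{Tr}(A^*A')$.

**Lemma 3.3.** *For $\eta=N^{-2/3}$, we have $\mathbb E\|P_\eta\Xi Q_\eta\|_2^2\prec N^{5/3}$.*

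*Proof.* Put
$$R=(XX^*+\eta^2)^{-1},\quad\widetilde R=(X^*X+\eta^2)^{-1},\quad t_k=\operatorname{Tr}R^k,\quad g_i=(\sigma_i^2+\eta^2)^{-1}.$$
At a given point $B$, let $\Delta_{ij}$ be the Laplacian along the complex line $B+\mathbb Cu_iv_j^*$. By (1.4), $\Delta_{ij}\log p\ge-4NK$. Thus
$$|u_i^*\Xi v_j|^2\le\frac{\Delta_{ij}p}{p}+4NK.$$

In terms of Wirtinger derivatives in the matrix entries,
$$\sum_{i,j}g_ig_j\Delta_{ij}p=4\sum_{a,b,c,d}R_{ca}\widetilde R_{bd}\,\bar\partial_{ab}\partial_{cd}\,p.$$
This expression is nonnegative where $p=0$, because such points are minima. Since $p$ is Schwartz, we may integrate by parts twice to get
$$\mathbb E\sum_{i,j}g_ig_j|u_i^*\Xi v_j|^2\le4\,\mathbb E\big[\mathcal D+NKt_1^2\big],\qquad\mathcal D=\sum_{a,b,c,d}\partial_{cd}\bar\partial_{ab}(R_{ca}\widetilde R_{bd}).\tag{3.3}$$

Direct differentiation, using $X\widetilde R=RX$, gives
$$\sum_{a,b}\bar\partial_{ab}(R_{ca}\widetilde R_{bd})=-2t_1(R^2X)_{cd},\qquad\partial_{cd}t_1=-(X^*R^2)_{dc},$$
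$$\sum_{c,d}\partial_{cd}(R^2X)_{cd}=Nt_2-t_1(t_1-\eta^2t_2)-t_2(N-\eta^2t_1)=-t_1(t_1-2\eta^2t_2).$$
Consequently
$$\mathcal D=2(t_3-\eta^2t_4)+2t_1^2(t_1-2\eta^2t_2).$$

Now $t_1=Nh/\eta$, $\ t_1-2\eta^2t_2=Nh'$, and $t_3\le\eta^{-4}t_1$. Also $g_i\ge1/(2\eta^2)$ when $\sigma_i\le\eta$. Since $N/\eta=N^3\eta^2=N^{5/3}$, inequality (3.3) gives
$$\mathbb E\|P_\eta\Xi Q_\eta\|_2^2\le16N^{5/3}\,\mathbb E\big[2h+2h^2h'+Kh^2\big].$$
By (2.3), $h-h_0\prec N^{-1/3}$, $\ h'\prec N^{1/3}$ and $\mathbb Eh'\prec1$. Hence
$$\mathbb E[h^2h']=h_0^2\,\mathbb Eh'+\mathbb E[(h^2-h_0^2)h']\prec1.$$
The other two terms also have expectation $O_\prec(1)$. Exceptional events are negligible by (2.1) and the moment bounds on $K$. ∎

## 4. Proof of Theorem B

### 4.1 Resampling the small block

Let $n=\lfloor N^{1/10}\rfloor$ and $X_>=\sum_{j>n}\sigma_ju_jv_j^*$. Choose isometries $U,V$ from $\mathbb C^n$ onto $\ker X_>^*$ and $\ker X_>$, as measurable functions of $X_>$. Then $X=X_>+UZV^*$ with $Z\in M_n(\mathbb C)$.

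The Jacobian of the singular value decomposition is proportional to $\prod_i\sigma_i\prod_{i<j}(\sigma_j^2-\sigma_i^2)^2$. Hence the conditional law of $Z$ given $X_>$ is proportional to $p(z_0+X_>+UZV^*)\,\nu(dZ)$, where $\nu$ is the probability measure
$$\nu(dZ)\propto\mathbf 1_{\{\|Z\|<\sigma_{n+1}\}}\prod_{j>n}\det(\sigma_j^2-Z^*Z)^2\,dZ.$$

**Lemma 4.1.** *Resampling $Z$ from $\nu$, with $X_>$ fixed, changes the law of $B$ by $O(N^{-1/100})$ in total variation.*

*Proof.* The measure $\nu$ is log-concave, because
$$\det(\sigma^2-Z^*Z)=\det\begin{pmatrix}\sigma&Z\\Z^*&\sigma\end{pmatrix}$$
and $\log\det$ is concave on positive matrices. Its support is convex, with diameter $d=2\sqrt n\,\sigma_{n+1}$.

Every log-concave probability measure whose support has diameter $d$ satisfies
$$\int\Big|\phi-\int\phi\,d\nu\Big|\,d\nu\le Cd\int|\nabla\phi|\,d\nu$$
with an absolute constant $C$ [18]. Apply this with $\phi=p/\int p\,d\nu$. The conditional total variation distance is then at most $Cd\,\mathbb E[\|U^*\Xi V\|_2\mid X_>]$.

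W.o.p., $\sigma_{n+1}\le Cn/N\le N^{-2/3}$. By Lemma 3.3, the total distance is therefore $O_\prec(n^{3/2}N^{-1}N^{5/6})=O_\prec(N^{-1/60})$. ∎

From now on we work with the resampled matrix. Statements that held w.o.p. now hold w.h.p., and the law of $X_>$ is unchanged. We have
$$\kappa NZ=\mathcal U\,\mathsf D_1\mathcal V^*,\qquad\mathsf D_1=\operatorname{diag}(s_1,\dots,s_n),$$
where $\mathcal U,\mathcal V$ are independent Haar unitaries, independent of $(X_>,\mathsf D_1)$.

### 4.2 The small singular values

For each fixed $\ell$, the vector $(s_j^G)_{j\le\ell}$ converges in law to the first $\ell$ points of a process $0<s_1^\infty<s_2^\infty<\cdots$. This is the hard-edge Bessel process in singular value coordinates [13].

**Lemma 4.2.** *For each $\ell$, $(s_j)_{j\le\ell}$ converges in law to $(s^\infty_j)_{j\le\ell}$. There is also $c_1\in(0,1)$ such that the events*
$$\mathcal A_q=\{s_1\ge2^{-q},\ \ s_j\ge c_1j\text{ for }q<j\le n\}$$
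*satisfy $\mathbb P(\mathcal A_q^c)\le C2^{-q}+O(N^{-c})$, uniformly in integers $q\ge1$.*

*Proof.* Put $J=\lfloor\sqrt N\rfloor$. For an increasing positive sequence $y=(y_j)_{n<j\le J}$, let $\nu_y$ be the probability measure on $(0,\infty)^n$ with density proportional to
$$\phi(s,y)=\prod_{i\le n}s_i\prod_{i<j\le n}(s_j^2-s_i^2)_+^2\prod_{i\le n<j\le J}(y_j^2-s_i^2)_+^2 .$$

By Lemma 2.1, w.o.p. the omitted factor $\prod_{i\le n,\,j>J}(1-s_i^2/s_j^2)^2$ equals $1+O(n^3/J)$, uniformly in $s=(s_1,\dots,s_n)$. So the conditional law of $s$ is within $O(N^{-1/5})$ in total variation of $\nu_y$, with $y_j=s_j$. The same holds for $s^G=(s_1^G,\dots,s_n^G)$, since the Gaussian weight contributes only a factor $e^{-O(n^3/N)}$.

Each factor $(x_2^2-x_1^2)_+^2$ is log-supermodular on $(0,\infty)^2$. Thus, for $y\le y'$ coordinatewise,
$$\phi(s\vee s',y')\,\phi(s\wedge s',y)\ge\phi(s,y)\,\phi(s',y').$$
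By the Holley–Preston inequality [19, 26], this implies that $\nu_{y'}$ stochastically dominates $\nu_y$. Also, $\nu_{\lambda y}$ is the dilation of $\nu_y$ by $\lambda$.

Fix $\varepsilon\in(0,1/2]$. By Lemma 2.1, the exterior configurations of the two ensembles w.o.p. satisfy $(1-\varepsilon)y^G\le y\le(1+\varepsilon)y^G$. Hence, uniformly over increasing sets $\mathcal A\subset\mathbb R^n$,
$$\mathbb P((1-\varepsilon)s^G\in\mathcal A)-O(N^{-c})\le\mathbb P(s\in\mathcal A)\le\mathbb P((1+\varepsilon)s^G\in\mathcal A)+O(N^{-c}).\tag{4.1}$$
Letting $N\to\infty$ and then $\varepsilon\to0$ proves the first claim.

For $X=G$, Gaussian integration by parts gives
$$1-\eta\,\mathbb Eh=\mathbb E\operatorname{tr}\big(G^*(GG^*+\eta^2)^{-1}G\big)=\mathbb Eh^2.$$
So $\mathbb Eh\le1$, and $\mathbb E\#\{j:s_j^G\le x\}\le\pi x$. The singular values of $G$ are determinantal with a positive semidefinite kernel. Bounding their factorial moments by Hadamard's inequality gives
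$$\mathbb P(s_j^G\le x)\le(\pi x)^j/j!.\tag{4.2}$$
Take $c_1=1/(4\pi e)$, sum over $j>q$, and apply (4.1) with $\varepsilon=1/2$. ∎

Together with Lemma 4.1, this proves conclusion (c).

### 4.3 Reduction to an $n\times n$ pencil

Use the bases given by $U,V$ on the small block and the singular vectors on its complement. In these bases,
$$\kappa N\Big(X-\frac w{\sqrt N}\Big)=\begin{pmatrix}\kappa NZ-wT_{11}&-wT_{12}\\-wT_{21}&\mathsf D_2-wT_{22}\end{pmatrix}.$$
Here $\mathsf D_2=\operatorname{diag}(s_j)_{j>n}$, and the blocks $T_{ab}$ depend only on $X_>$. The upper left $n\times n$ block of $\mathsf T$ is $\mathcal U^*T_{11}\mathcal V$.

Corollary 3.2 with $\mu=n$, together with $s_{n+1}\asymp n$, gives
$$\|T_{11}\|\prec\sqrt n,\qquad\|T_{12}\mathsf D_2^{-1/2}\|+\|\mathsf D_2^{-1/2}T_{21}\|\prec1,\qquad\|\mathsf D_2^{-1/2}T_{22}\mathsf D_2^{-1/2}\|\prec n^{-1/2}.\tag{4.3}$$

Fix $L>0$. By (4.3), w.o.p. $\mathsf D_2-wT_{22}$ is invertible for all $|w|\le2L$. On that disc, the holomorphic function
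$$M(w)=wT_{11}+w^2T_{12}(\mathsf D_2-wT_{22})^{-1}T_{21}$$
satisfies
$$\sup_{|w|\le 2L}\|M(w)-wT_{11}\|_2\prec\sqrt n.\tag{4.4}$$
By the Schur complement formula, the points $\sqrt N(\lambda_j-z_0)$ in this disc are exactly the zeros, with multiplicity, of
$$F_N(w)=\det\big(I-\mathsf D_1^{-1}\mathcal U^*M(w)\mathcal V\big).$$
Note that $F_N(0)=1$. On the exceptional event we set $F_N=1$.

**Lemma 4.3.** *W.h.p., $n^{-2}\|T_{11}\|_2^2=\beta+O(N^{-c})$, where $\beta=4\rho/\pi$.*

*Proof.* Put
$$\mu=\sqrt n,\qquad\eta=\frac{\mu}{\kappa N},\qquad r=\mu^{1/6},\qquad b_i=\frac{\mu}{s_i^2+\mu^2}.$$
Then
$$Nf(z_0+w/\sqrt N,\eta)-Nf(z_0,\eta)=\log|\det(I-A_w)|,$$
where
$$A_w=\begin{pmatrix}-i\mu&\mathsf D\\\mathsf D&-i\mu\end{pmatrix}^{-1}\begin{pmatrix}0&w\mathsf T\\\bar w\mathsf T^*&0\end{pmatrix}.$$
The first factor is normal, and its absolute value is $(\mathsf D^2+\mu^2)^{-1/2}$ on each block.

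Consider first the original matrix $B$. By Corollary 3.2, for $|w|=r$ the matrix $A_w$ is similar to one with operator norm $O_\prec(r\mu^{-1/2})$ and Hilbert–Schmidt norm $O_\prec(r)$. The terms of order at least three in the expansion of $\log\det(I-A_w)$ therefore sum to $O_\prec(r^3\mu^{-1/2})=O_\prec(1)$.

Average over the circle $|w|=r$. The linear term vanishes, and the quadratic term gives $r^2\sum_{i,j}b_ib_j|\mathsf T_{ij}|^2$. By (L) and Taylor expansion of $S$, the same circle average equals $\pi\rho r^2+O_\prec(1)$. Thus
$$\sum_{i,j}b_ib_j|\mathsf T_{ij}|^2=\pi\rho+O_\prec(r^{-2}).$$

We have $b_i(s_i+\mu)\le2$ for all $i$, and $b_i(s_i+\mu)\le C\mu/n$ for $i>n$. By Corollary 3.2, the terms with $\max(i,j)>n$ contribute $O_\prec(\mu/n)$. By (2.3), (2.4) and Lemma 2.1, $\sum_{i\le n}b_i=\pi/2+O(N^{-c})$ w.o.p.

Let $\mathsf b=\operatorname{diag}(b_i)_{i\le n}$. For the resampled matrix we conclude that, w.h.p.,
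$$Y:=\|\mathsf b^{1/2}\mathcal U^*T_{11}\mathcal V\mathsf b^{1/2}\|_2=\sqrt{\pi\rho}+O(N^{-c}),\qquad\operatorname{Tr}\mathsf b=\frac\pi2+O(N^{-c}).$$

Now condition on $(X_>,\mathsf D_1)$. Then $\mathbb EY^2=(\operatorname{Tr}\mathsf b)^2\|T_{11}\|_2^2/n^2$. As a function of $(\mathcal U,\mathcal V)$, $Y$ has Lipschitz constant $O(\|T_{11}\|/\mu)=O_\prec(1)$ for the Hilbert–Schmidt metric. Haar measure on $\mathrm U(n)$ satisfies a Poincaré inequality with constant $C/n$ in this metric [25]. So the conditional variance of $Y$ is $O_\prec(1/n)$.

By Chebyshev's inequality, w.h.p. $Y=(\operatorname{Tr}\mathsf b)\|T_{11}\|_2/n+O(N^{-c})$. Comparing the two expressions for $Y$ proves the lemma. ∎

### 4.4 The limit of the determinant

Call $X_>$ *good* if Lemma 4.3 holds and (4.3) and (4.4) hold with a factor $N^{1/1000}$. This happens w.h.p.

Put $\widetilde M=\mathcal U^*M\mathcal V$ and $s_I=\prod_{j\in I}s_j$. Expansion in principal minors gives
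$$F_N(w)=\sum_{I\subset[n]}(-1)^{|I|}s_I^{-1}\det\widetilde M(w)_{I}.$$
Condition on a good $X_>$ and on $\mathsf D_1$. The terms of this sum are orthogonal, because the law of $\widetilde M$ is invariant under multiplication of its rows by phases.

For $|I|=k$ and $|w|\le2L$, Schur orthogonality on $\Lambda^k\mathbb C^n$ gives
$$\mathbb E|\det\widetilde M(w)_I|^2=\frac{\|\Lambda^kM(w)\|_2^2}{\binom nk^2}\le\frac{\|M(w)\|_2^{2k}}{k!}\Big(\frac kn\Big)^{2k}\le C_L^k\,k!.$$
On $\mathcal A_q$ we have $s_I^{-2}\le e^{Cq^2}c_1^{-2|I|}\prod_{j\in I}j^{-2}$. The product formula for $\sinh$ shows that, for every $A>0$,
$$\sum_{I\subset\mathbb N\text{ finite}}A^{|I|}\,|I|!\prod_{j\in I}j^{-2}=\sum_{k\ge0}\frac{A^kk!\,\pi^{2k}}{(2k+1)!}<\infty.$$

Let $\|\cdot\|_{\mathcal H}$ be the norm of the Hardy space $H^2$ on the disc $|w|<2L$. Let $F_N^{(\ell)}$ be the sum restricted to $I\subset[\ell]$. We have shown that, for good $X_>$ and on $\mathcal A_q$,
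$$\mathbb E_{\mathcal U,\mathcal V}\|F_N\|_{\mathcal H}^2\le e^{Cq^2},\qquad\mathbb E_{\mathcal U,\mathcal V}\|F_N-F_N^{(\ell)}\|_{\mathcal H}^2\le e^{Cq^2}\epsilon_\ell,\tag{4.5}$$
where $\epsilon_\ell\to0$ as $\ell\to\infty$, independently of $N$.

Now fix $\ell$. By (4.4), each entry of $\mathcal U^*(M(w)-wT_{11})\mathcal V$ has conditional second moment $o(1)$, uniformly in $w$.

Realize the first $\ell$ columns of $\mathcal U$ and $\mathcal V$ as $\Gamma_a(\Gamma_a^*\Gamma_a)^{-1/2}$, $a=1,2$, where the $\Gamma_a$ are independent $n\times\ell$ standard complex Gaussian matrices. Then $\Gamma_a^*\Gamma_a/n\to I$. Given $\Gamma_2$, the rows of $\Gamma_1^*T_{11}\Gamma_2/n$ are independent Gaussian vectors with covariance determined by $\Gamma_2^*T_{11}^*T_{11}\Gamma_2/n^2$. This matrix has mean $(\beta+o(1))I$, and its entries have variance at most $\|T_{11}\|^2\|T_{11}\|_2^2/n^4=o(1)$.

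Hence the $\ell\times\ell$ corner of $\widetilde M(w)$ converges in conditional law to the corner of $\sqrt\beta\,w\Gamma$, where $\Gamma$ is an infinite standard complex Gaussian matrix. The convergence is uniform over good $X_>$.

By Lemma 4.2 and (4.5), $F_N$ therefore converges in law in $\mathcal H$ to
$$F_\infty(w)=\sum_{I\subset\mathbb N\text{ finite}}\frac{(-\sqrt\beta\,w)^{|I|}\det\Gamma_I}{s_I^\infty},$$
with $\Gamma$ independent of $s^\infty$. This series converges in $L^2$ conditionally on $s^\infty$, because (4.2) passes to the limit and $\mathbb E|\det\Gamma_I|^2=|I|!$. Since $F_\infty(0)=1$, Hurwitz's theorem gives convergence of the zero processes in the disc.

To identify the limit, let $\Gamma^{N}$ be an $N\times N$ standard complex Gaussian matrix independent of $G$, and consider
$$F_N^{\rm sph}(w)=\frac{\det\big(\frac2\pi NG-\sqrt\beta\,w\Gamma^N\big)}{\det\big(\frac2\pi NG\big)}\ \overset{d}{=}\ \sum_{I\subset[N]}\frac{(-\sqrt\beta\,w)^{|I|}\det\Gamma_I}{s_I^G}.$$
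The same truncation argument, using (4.2), gives $F_N^{\rm sph}\to F_\infty$ in law.

In the variable $\xi=w\sqrt{\pi\rho/N}$, the zeros of $F_N^{\rm sph}$ are those of $\det(\sqrt NG-\xi\Gamma^N)$. By Krishnapur's theorem [22], these zeros are determinantal with kernel
$$\frac N\pi\,\frac{(1+\xi\bar\xi')^{N-1}}{[(1+|\xi|^2)(1+|\xi'|^2)]^{(N+1)/2}}.$$
After dilation by $\sqrt N$, this kernel converges locally uniformly to $\mathsf K$. So the zeros of $F_\infty$, multiplied by $\sqrt{\pi\rho}$, form the Ginibre process. Since $L$ is arbitrary, Lemma 4.1 now gives the convergence in distribution in (b).

It remains to prove convergence of the correlation functions. Jensen's formula gives $\mathcal N_L\le C\log\|F_N\|_{\mathcal H}^2$. By (4.5), Markov's inequality, and Lemmas 4.1 and 4.2, the original matrix satisfies
$$\mathbb P(\mathcal N_L>C'q^2)\le C2^{-q}+O(N^{-c})$$
uniformly in $q$. We also have $\mathcal N_L\le N$, and $\mathcal N_L\prec1$ by Lemma 2.2. Together these bounds give $\sup_N\mathbb E\mathcal N_L^k<\infty$ for every $k$. The sums in (b) are therefore uniformly integrable, and their expectations converge. This proves Theorem B. ∎

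## 5. Brownian motion satisfies (L)

### 5.1 The Hamilton–Jacobi equation

Let $f_s$ be the function $f$ for the matrix $B_s$. Write
$$X=B_s-z,\quad R=(XX^*+\eta^2)^{-1},\quad h=\eta\operatorname{tr}R,\quad u=\operatorname{tr}(X^*RB_s).$$
The Itô rules are $dW\,A\,dW^*=\operatorname{tr}(A)\,ds$ and $dW\,A\,dW=\zeta\operatorname{tr}(A)\,ds$. They give
$$df_s=\big[\eta h\operatorname{tr}(RB_sB_s^*)+\operatorname{Re}(\zeta u(1-u))\big]ds+2\operatorname{Re}\operatorname{tr}(X^*RB_s\,dW).\tag{5.1}$$

We have
$$h=\tfrac12\partial_\eta f_s,\qquad u=1-\eta h-z\partial_zf_s,\qquad\operatorname{tr}(RB_sB_s^*)=2\operatorname{Re}u-1+\eta h+|z|^2h/\eta.$$
With $y=(z,\eta)$, the drift in (5.1) is therefore
$$\mathscr H(y,\nabla f_s)=(|z|^2+\eta^2)h^2+\eta h(2\operatorname{Re}u-1)+\operatorname{Re}(\zeta u(1-u)).$$
The function $\mathscr H$ is a polynomial, of degree two in the gradient.

Let $S(s,z,\eta)=\tau\log((b_s-z)(b_s-z)^*+\eta^2)$, where $\tau$ is the trace for the free limit $b_s$. Convergence in $*$-distribution [4] gives $f_s\to S(s,\cdot)$ almost surely for $\eta>0$. By (2.1), $S$ is smooth in $y$ and the gradients converge boundedly. The expectations of $f_s$ converge as well, since $\mathbb E\operatorname{tr}B_sB_s^*$ is bounded.

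Take expectations in (5.1) and let $N\to\infty$. It follows that $S$ is a smooth solution of
$$\partial_sS=\mathscr H(y,\nabla S)\quad(\eta>0),\qquad S(0,z,\eta)=\log(|1-z|^2+\eta^2).\tag{5.2}$$
For $\zeta=0$ this is the equation of [11]. By definition, the Brown measure of $b_t$ is $\frac1{4\pi}\Delta_zS(t,\cdot,0^+)$.

**Lemma 5.1.** *Let $z_0\in\Sigma$. On a neighborhood of $(z_0,0)$ there is a smooth family of diffeomorphisms onto their images, $\Phi_s$ for $0\le s\le t$, with $\Phi_t=\mathrm{id}$ and the following properties for $\eta>0$:*

1. *$\partial_s\Phi_s=-\nabla_P\mathscr H(\Phi_s,\nabla S(s,\Phi_s))$, where $P$ denotes the gradient variable;*
2. *the $\eta$-coordinate of $\Phi_s(z,\eta)$ is comparable to $\eta+t-s$;*
3. *$S(s,\Phi_s(y))$ extends smoothly to $\eta=0$, jointly in $s\in[0,t]$ and $y$.*

*Moreover, $\frac12\partial_\eta S(t,z_0,0)$ and $\frac1{4\pi}\Delta_zS(t,z_0,0)$ are positive, and are given by (1.3) and (1.2).*

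*Proof.* **Coordinates.** Put
$$z=\frac{e^{a+i\theta}}{\cosh r},\qquad\eta=e^a\tanh r,\qquad\widetilde S=S-\log|z|.$$
Evaluated at $\nabla S$, the quantities $h$ and $u$ become
$$2e^ah=\widetilde S_r+\widetilde S_a\tanh r,\qquad 2u=1-(\widetilde S_a-i\widetilde S_\theta).$$
So (5.2) reads
$$4\,\partial_s\widetilde S=\widetilde S_r^2-\widetilde S_a^2\tanh^2r+\operatorname{Re}\big[\zeta\big(1-(\widetilde S_a-i\widetilde S_\theta)^2\big)\big],$$
with initial value $\log(2\cosh a\cosh r-2\cos\theta)$.

**Characteristics.** Hamilton's equations conserve
$$A=\widetilde S_a,\qquad\Theta=\widetilde S_\theta,\qquad E^2=\widetilde S_r^2-A^2\tanh^2r.$$
The positions satisfy
$$\dot r=-\tfrac12\widetilde S_r,\qquad\dot a+i\dot\theta=\tfrac12A\tanh^2r+\tfrac12\zeta(A-i\Theta).$$

Start at $(a_0,\theta_0,r_0)$ with $r_0>0$. Define $\chi>0$ by $\cosh\chi=\cosh a_0\cosh r_0$, and put $j=(\cosh\chi-\cos\theta_0)^{-1}$. The initial data give
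$$A=j\cosh\chi\tanh a_0,\quad\Theta=j\sin\theta_0,\quad E=j\sinh r_0,\quad\omega:=\sqrt{E^2+A^2}=j\sinh\chi.$$
The $r$-momentum stays at least $E>0$. The trajectories exist for all times and continue smoothly through $r=0$.

The variable $v=\sinh r$ solves $\dot v=-\frac12\sqrt{E^2+\omega^2v^2}$. It reaches zero at time
$$\frac2\omega\operatorname{arsinh}\frac{\omega\sinh r_0}{E}=\frac{2\chi}\omega=T(\chi,\theta_0).$$
With $v_0=\sinh r_0$, we also have
$$\frac A2\int_0^T\frac{ds}{\cosh^2r}=\int_0^{v_0}\frac{A\,dv}{(1+v^2)\sqrt{E^2+\omega^2v^2}}=\operatorname{artanh}\frac{Av_0}{\sqrt{E^2+\omega^2v_0^2}}=a_0.$$
Hence the position at time $T$ is given by
$$\log z=i\theta_0+\tfrac T2A+\tfrac T2\zeta(A-i\Theta).$$

Since $\partial_\chi T>0$, the triple $(T,\theta_0,A)$ is a smooth coordinate system on the initial points, in which $A$ ranges over $(-\omega,\omega)$. On the surface $T=t$ we have $t\Theta/2=\psi(\theta_0)$, and $x=tA/2$ ranges over $(-\chi,\chi)$. The endpoints of these trajectories are thus exactly the points (1.1).

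**Nondegeneracy.** Let $k(\lambda)=\frac t2\coth\frac\lambda2$. Along the curve $\lambda=\chi(\theta)+i\theta$ we have
$$k(\lambda)=\chi-i\psi,\qquad|k'(\lambda)|=\frac{\chi}{\sinh\chi}<1.$$
Differentiating along the curve gives $\chi'^2+\psi'^2<\chi'^2+1$, so $|\psi'|<1$. The Jacobian of $(x,\theta)\mapsto\log z$ in (1.1) is
$$\operatorname{Re}\big[(1+\bar\zeta)(1-\zeta\psi')\big]=\mathcal J>0.$$

Let $\Psi_s$ send an initial point to its position at time $s$. Consider the initial point whose trajectory reaches $(z_0,0)$ at time $t$. At that point $D\Psi_t$ is invertible: it maps the surface $T=t$ nondegenerately into $\{r=0\}$, and $\partial_Tr(t)=E/2>0$.

While $r>0$, the momentum along a trajectory equals the gradient of the smooth solution of (5.2). So for $s<t$, $\Psi_s$ is locally the flow of a smooth vector field, and $D\Psi_s$ is again invertible.

Put $\Phi_s=\Psi_s\circ\Psi_t^{-1}$ on a sufficiently small neighborhood of $(z_0,0)$. Property 1 holds by construction. Property 2 holds because $-\dot r$ is bounded above and below by positive constants. Property 3 follows by integrating $\frac{d}{ds}S=\mathscr H-P\cdot\nabla_P\mathscr H$ along the smooth Hamiltonian trajectories.

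**The constants.** At the endpoint, $\partial_\eta S=E/|z|$ and $E=\frac2t\sqrt{\chi^2-x^2}$. This gives (1.3). With $\xi=\log z$, we have $\partial_\xi\widetilde S=(x-i\psi)/t$ at $r=0$. Differentiating by means of (1.1) gives $\partial_{\bar\xi}\partial_\xi\widetilde S=(1+\psi')/(2t\mathcal J)$. This gives (1.2). ∎

### 5.2 The local law

**Proposition 5.2.** *For every $z_0\in\Sigma$, the matrix $B_t$ satisfies (L) with $S=S(t,\cdot)$.*

*Proof.* Fix a small $\delta>0$ and $0<\gamma<\delta/4$. Let $\mathcal B$ be the box
$$|\operatorname{Re}(z-z_0)|\le c,\qquad|\operatorname{Im}(z-z_0)|\le c,\qquad N^{-1+\delta}\le\eta\le c,$$
where $c$ is small enough for Lemma 5.1 to apply. For $y=(z,\eta)\in\mathcal B$, set
$$g_s(y)=f_s(\Phi_sy)-S(s,\Phi_sy),\qquad\ell_s=\eta+t-s.$$

We have $g_0=0$. By property 1, the part of the drift of $g_s$ that is linear in $\nabla f_s-\nabla S$ cancels. Since $\mathscr H$ is quadratic in the gradient and $D\Phi_s$ has bounded inverse,
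$$dg_s=O(|\nabla g_s|^2)\,ds+d\mathcal M_s.\tag{5.3}$$
Here $\mathcal M$ is the martingale from (5.1), evaluated along $\Phi_sy$. It satisfies
$$d\langle\mathcal M\rangle_s\le CN^{-3}\operatorname{Tr}(B_s^*RB_s)\,ds\le CN^{-2}(1+h/\ell_s)\,ds,$$
where the last step uses $B_s=X+z$.

Stop at the first time when $\sup_{\mathcal B}|g_s|=N^{-1+\gamma}$. By (2.1) and Lemma 5.1, $|\nabla^kg_s|\le C_k\ell_s^{-k}$. Each $y\in\mathcal B$ lies in a cube contained in $\mathcal B$, of side comparable to $\ell_s$, on which $\ell_s$ varies by a bounded factor. Before the stopping time, (2.2) therefore gives
$$|\nabla g_s|\le N^{-1+2\gamma}/\ell_s\le1.\tag{5.4}$$
In particular, $h\le C$.

The stopped drift integral in (5.3) is then at most
$$CN^{-2+4\gamma}\int_0^t\ell_s^{-2}\,ds\le\frac{CN^{4\gamma}}{N^2\eta}=o(N^{-1}).\tag{5.5}$$
The stopped quadratic variation is at most $CN^{-2}\log N$. By the exponential martingale inequality, w.o.p. the stopped martingale stays below $N^{-1+\gamma/2}$ in modulus at every point of a grid of mesh $N^{-3}$ in $\mathcal B$.

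Since $g_s$ is $CN$-Lipschitz, w.o.p. the stopping time is not reached by time $t$. As $\gamma$ is arbitrarily small, $|f_t-S|\prec1/N$.

Finally, take expectations in (5.3) without stopping. The martingale has mean zero. The bound (5.4) holds w.o.p. for all $s\le t$, and $|\nabla g_s|\le CN$ always. So (5.5) gives $|\mathbb Eg_t|\prec1/(N^2\eta)$. ∎

## 6. Brownian motion satisfies (D)

**Proposition 6.1.** *For $t>0$ and $|\zeta|<1$, the matrix $B_t$ satisfies (D).*

*Proof.* **Smoothness.** Fix $N$. The generator of $B$ is left-invariant and elliptic. Its heat kernel is therefore smooth and positive. The kernel and each of its left-invariant derivatives are bounded by $Ce^{-c\,d(I,b)^2}$, where $d$ is the Riemannian distance [27, Chapter III].

We have $d(I,b)\ge c_N\log\max(\|b\|,\|b^{-1}\|)$, and Haar measure is $|\det b|^{-2N}db$. Hence the Lebesgue density $p$ of $B_t$, and all its Euclidean derivatives, decay faster than any power of $\|b\|+\|b^{-1}\|$. Extended by zero to singular matrices, $p$ is a Schwartz function.

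**A change of measure.** For $\xi\in M_N(\mathbb C)$, let $\widetilde B_s=e^{-s\xi/t}B_s$. This process solves the equation for $B$ with $dW$ replaced by $dW-t^{-1}\widetilde B_s^{-1}\xi\widetilde B_s\,ds$.

The Cameron–Martin pairing for $W$ is
$$\langle A,dW\rangle=N\operatorname{Re}\operatorname{Tr}(A\,dW'),\qquad W'=e^{-i\vartheta}(W_1/\alpha_1-iW_2/\alpha_2),$$
and $\langle A,A\rangle\le CN\|A\|_2^2$. Neither $B$ nor $\widetilde B$ explodes in $\mathrm{GL}(N,\mathbb C)$, so Girsanov's theorem applies by localization. Comparing the densities of the endpoints gives, for almost every $b$,
$$\frac{p(e^\xi b)\,e^{2N\operatorname{Re}\operatorname{Tr}\xi}}{p(b)}=\mathbb E\Big[\exp\Big(-\frac Nt\operatorname{Re}\operatorname{Tr}(\xi Y_t)-\mathcal Q(\xi)\Big)\,\Big|\,B_t=b\Big].$$
Here
$$Y_t=\int_0^tB_s\,dW'_s\,B_s^{-1},\qquad0\le\mathcal Q(\xi)\le CN\|\xi\|_2^2\,\sup_{s\le t}\|B_s\|^2\|B_s^{-1}\|^2.$$

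Define
$$K_1(b)=C\,\mathbb E\Big[1+\|Y_t\|+\sup_{s\le t}\|B_s\|^2\|B_s^{-1}\|^2\,\Big|\,B_t=b\Big]$$
with $C$ large. Jensen's inequality gives
$$\log p(e^\xi b)\ge\log p(b)+\operatorname{Re}\operatorname{Tr}(\Lambda(b)\xi)-NK_1(b)\|\xi\|_2^2,\tag{6.1}$$
where $\Lambda(b)=-2NI-\frac Nt\mathbb E[Y_t\mid B_t=b]$ satisfies $\|\Lambda(b)\|\le NK_1(b)$. Outside one null set of $b$, (6.1) holds for a countable dense set of $\xi$, and hence for all $\xi$ by continuity.

Put $K=\infty$ on that null set, and $K(b)=5K_1(b)(1+\|b^{-1}\|^2)$ elsewhere. If $\|H\|_2\le1/K(b)$, then $b+H=e^\xi b$ with $\xi=\log(I+Hb^{-1})$. We have $\|\xi\|_2\le2\|Hb^{-1}\|_2$, and the trace norm of $\xi-Hb^{-1}$ is at most $\|Hb^{-1}\|_2^2$. So (6.1) yields
$$\log p(b+H)\ge\log p(b)+\operatorname{Re}\operatorname{Tr}(\Lambda(b)Hb^{-1})-NK(b)\|H\|_2^2.$$
Since $\log p$ is differentiable at $b$, the linear term must be its differential. This proves (1.4).

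**Moments of $K$.** By Itô's formula, the drift of $\operatorname{tr}(B_sB_s^*)^k$ is a sum of $O_k(1)$ terms. Each is a bounded multiple of a product of at most two normalized traces of words in $B_s,B_s^*$, of total length $2k$. By Hölder's inequality, each term is $O(\operatorname{tr}(B_sB_s^*)^k)$. Gronwall's lemma gives $\mathbb E\operatorname{tr}(B_sB_s^*)^k\le C_k$ for $s\le t$.

The process $e^{-\zeta s/2}B_s$ is a martingale, so Doob's inequality gives
$$\mathbb E\sup_{s\le t}\|B_s\|^{2k}\le C_kN.$$
The same argument applies to $B_s^{-1}$, which solves $dB^{-1}=(-dW+\frac\zeta2ds)B^{-1}$.

Similarly, the drift of $\operatorname{tr}(Y_sY_s^*)^k$ is at most
$$C_k\|B_s\|^2\|B_s^{-1}\|^2\big(\operatorname{tr}(Y_sY_s^*)^k\big)^{1-1/k}.$$
Young's inequality and Gronwall's lemma give $\mathbb E\operatorname{tr}(Y_tY_t^*)^k\le C_kN$. Hence $\mathbb E\|Y_t\|^{2k}\le C_kN^2$.

It follows that $\mathbb EK(B_t)^k\le C_kN^2$ for every $k$. Applying this to higher moments and using Hölder's inequality improves the bound to $C_{k,\varepsilon}N^\varepsilon$. ∎

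**Proof of Theorem A.** By Propositions 5.2 and 6.1, Theorem B applies at every $z_0\in\Sigma$. Lemma 5.1 identifies the constants, which gives (b) and (c). For (a), cover $\mathcal K$ by finitely many discs on which (2.5) holds with the same function $S(t,\cdot,0)$. Then (2.6) holds for every $\varphi$ supported in $\mathcal K$. ∎

**Remark.** Edelman's formula [12] states that $\mathbb P(N\sigma_1(G)>x)=e^{-x^2}$. Part (c) therefore gives
$$\mathbb P\big(Nh_0(z_0)\,\sigma_1(B_t-z_0)>x\big)\to e^{-x^2}\qquad(x\ge0).$$
This is the limit law of the resolvent norm at each bulk point. For comparison, universality of the least singular value of sparse matrices with independent entries was proved in [10] using Dyson Brownian motion.
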